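\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\jac}{\operatorname{jac}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\pf}{\noindent\textbf{Proof:} }
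\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Effective Superrigidity for Automorphism Groups of Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove superrigidity and the congruence subgroup property for $\Aut(F_n)$ in a range growing with $n$. Let $n$ be large, and let $W$ be an irreducible complex representation of a subgroup $\Lambda$ with $[\Aut(F_n):\Lambda]\cdot\dim W\le 2^{n^2/3000}$. If the Zariski closure of the image has dimension at most $2^{n/100}$, then on an explicit congruence subgroup $W$ is obtained algebraically from the homology of a finite index subgroup of $F_n$. We also prove Harman's conjecture on the representation growth of $SL_n(\Z_p)$.
\end{abstract}

\section{Introduction}

For $n\ge3$, every finite dimensional complex representation of $SL_n(\Z)$ agrees with an algebraic representation of $SL_n(\C)$ on some congruence subgroup \cite{BMS}. This combines two theorems, superrigidity and the congruence subgroup property. Harman \cite{Ha} made it effective: the level of the congruence subgroup, which he calls the \emph{depth}, is bounded in terms of the dimension, and it stays bounded along any sequence of representations of exponential growth. He then used superrigidity to describe pointwise finite dimensional $VIC(\Z)$-modules. The examples motivating that theory come from the automorphism group $\Gamma=\Aut(F)$ of the free group $F=F_n$, and for this group neither of the two theorems is known. Here we prove both in a range.

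First we say what the standard representations of $\Gamma$ are. For $q\ge1$, let $N_q$ be the intersection of the normal subgroups of $F$ of index at most $q$. The \emph{congruence subgroup of depth $q$} is
$$\Gamma[q]=\ker\big(\Gamma\to\Aut(F/[N_q,N_q]N_q^3)\big).$$
The extra layer of exponent $3$ is there to kill determinants. The subgroups $\Gamma[q]$ are cofinal among all congruence subgroups.

The role of $SL_n(\C)$ is played by a family of groups found by Grunewald and Lubotzky \cite{GL}. For a surjection $g\colon F\to G$ onto a finite group, the stabilizer $\Gamma_g$ of $g$ acts on
$$H_1(\ker g;\C)=\bigoplus_{\sigma\in\operatorname{Irr}G}\sigma^*\otimes H_1(F;\sigma).$$
On a finite index subgroup $\Gamma_g^1$ this gives a homomorphism
$$\eta_g\colon\Gamma^1_g\to \mathbf H_g=\prod_{\sigma\in\operatorname{Irr}G}SL(H_1(F;\sigma)).$$
For trivial $G$ it is the usual map onto $SL_n(\Z)$. Our main theorem says that in a large range there is nothing else.

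\medskip
\noindent\textbf{Theorem \ref{main}} \emph{Let $n$ be sufficiently large. Let $\Lambda\subseteq\Aut(F_n)$ be a subgroup and $\rho\colon\Lambda\to GL(W)$ an irreducible complex representation with
$$D=[\Aut(F_n):\Lambda]\cdot\dim W\le2^{n^2/3000}.$$
Suppose that the Zariski closure of $\rho(\Lambda)$ has dimension at most $2^{n/100}$, and put $q=D^{5/n}$. Then there are a surjection $g\colon F_n\to G$ with $|G|\le q$ and an algebraic representation $\tilde\rho\colon\mathbf H_g\to GL(W)$ such that $\Gamma[q]\subseteq\Lambda\cap\Gamma_g^1$ and $\rho=\tilde\rho\circ\eta_g$ on $\Gamma[q]$.}

\medskip
\noindent\textbf{Remark:} The condition on the Zariski closure is automatic if $\dim W\le2^{n/200}$. Every finite group $G$ occurs once $n$ is large, since $[\Gamma:\Gamma_g]\le|G|^n$. Some semisimplicity hypothesis is necessary, because of the actions of $\Gamma$ on nilpotent quotients of $F$.

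\medskip
The condition on the Zariski closure can be dropped for an important class of representations, which includes the unitary ones.

\medskip
\noindent\textbf{Theorem \ref{finitetype}} \emph{Let $n$ be sufficiently large and let $V$ be a complex representation of $\Aut(F_n)$ of dimension at most $2^{n^2/3000}$. If a Nielsen transvection acts semisimply on $V$, then $\Gamma[q]$ acts trivially for $q=(\dim V)^{3/(2n)}$.}

\medskip
A bound on the dimension is needed here. Malestein and Putman \cite{MP} constructed representations with infinite image in which transvections have finite order.

Two lines of earlier work should be compared with these theorems.
\begin{enumerate}
\item Low dimensional representations of the whole group were studied by Potapchik and Rapinchuk \cite{PR} in a range linear in $n$, and by Kielak \cite{Ki} for $\operatorname{Out}(F_n)$ in a quadratic range. Nontrivial groups $G$ do not yet appear there. In arbitrary dimension there are restrictions on the images of certain free subgroups, going back to Formanek and Procesi \cite{FP}; see \cite{AG,BW} for recent work in that direction.
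\item The congruence subgroup property is known for $\Aut(F_2)$ \cite{As,BER} and is open for $n\ge3$. Baumeister, Kielak and Pierro \cite{BKP} found the smallest nontrivial finite quotient of the index two subgroup $\SAut(F_n)$, and gave an exponential lower bound for the index of a proper subgroup. Taking $W$ trivial in Theorem \ref{main} shows that all subgroups of index at most $2^{n^2/3000}$ are congruence subgroups.
\end{enumerate}

\noindent Here is the plan of the paper.
\begin{itemize}
\item Section \ref{rows} studies the groups of transvections $x\mapsto xw$. They act virtually unipotently, with composition factors that factor through small finite groups.
\item Section \ref{finite} treats the case where these groups have finite image, and proves Theorem \ref{finitetype}.
\item Section \ref{algebraic} treats the case where they have infinite image, and proves Theorem \ref{main}.
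\item Section \ref{applications} gives applications, including Harman's conjecture, and Section \ref{questions} says what remains open.
\end{itemize}

\section{The action of transvections}\label{rows}

\subsection{Conventions and background}

Representations are complex and finite dimensional, and $n$ is larger than an absolute constant. We fix
$$m=\lfloor n/4\rfloor,\qquad k=\lfloor m/20\rfloor,\qquad L=km/4\ge n^2/1300,\qquad \varepsilon=2^{-m/6}.$$
A strictly increasing chain of subgroups in a group of order at most $2^k$ has at most $k$ steps. So any generating set of such a group contains one of size at most $k$. We use this without comment.

Let $X$ be a basis of $F$, and for $B\subseteq X$ let $F_B$ be the subgroup generated by $B$. Automorphisms of $F_B$ are extended to $F$ by fixing the other letters. For $x\in X\setminus B$ and $w\in F_B$, define
$$r_x(w)\colon x\mapsto xw,\qquad \ell_x(w)\colon x\mapsto w^{-1}x,$$
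with all other letters fixed. We call the homomorphisms $r_x,\ell_x\colon F_B\to\Gamma$ the \emph{rows} with \emph{index} $x$ and \emph{alphabet} $B$. Different rows with the same alphabet commute. Inverting $x$ conjugates $r_x$ to $\ell_x$, and $\varphi r_x(w)\varphi^{-1}=r_x(\varphi(w))$ for $\varphi\in\Aut(F_B)$. The \emph{Nielsen transvections} are the $r_x(y)^{\pm1}$ and $\ell_x(y)^{\pm1}$ for distinct $x,y\in X$. They generate $\SAut(F)$, the kernel of $\det\colon\Gamma\to\{\pm1\}$.

If $\rho$ is a representation of a finite index subgroup $\Lambda\subseteq\Gamma$ and $H\subseteq\Gamma$ is a subgroup, $\Lie_\rho(H)$ denotes the Lie algebra of the Zariski closure of $\rho(H\cap\Lambda)$. It does not change when $\Lambda$ is replaced by a finite index subgroup.

We rely on two substantial published results.

\begin{theorem}[\cite{KKN}]\label{T}
There is a constant $c_0>0$ such that for $n\ge6$ the group $\SAut(F_n)$ has property (T), with Kazhdan constant at least $c_0/\sqrt n$ for the set of Nielsen transvections.
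\end{theorem}

\begin{theorem}[\cite{GL}]\label{GLthm}
Suppose $n\ge4$ and the surjection $g\colon F_n\to G$ kills an element of some basis. Then the image of $\eta_g$ is an arithmetic subgroup of $\mathbf H_g$. In particular it is Zariski dense.
\end{theorem}

Call an irreducible representation of a free group \emph{small} if its image has order at most $2^k$. If $|B|>2k$, any two small representations of $F_B$ kill a common element of some basis. A subalgebra of a sum of simple Lie algebras that surjects onto every pair of summands is the whole sum. So Theorem \ref{GLthm} gives:

\begin{corollary}\label{dense}
Let $|B|>2k$. The action of a finite index subgroup of $\Aut(F_B)$ on $\bigoplus_{\sigma\text{ small}}H_1(F_B;\sigma)$ has a Zariski closure with Lie algebra $\bigoplus_{\sigma\text{ small}}\fsl(H_1(F_B;\sigma))$.
\end{corollary}

We also need to keep track of determinants. The Fox Jacobian of $\varphi\in\Gamma$, with entries taken in $\Z[F^{ab}]$, has determinant $\det(\varphi)\jac(\varphi)^{-1}$ for a unique $\jac(\varphi)\in F^{ab}$. By the chain rule $\jac$ is a crossed homomorphism, and
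$$\jac(r_x(w))=1,\qquad\jac(\ell_x(w))=w.$$
Evaluated in any representation $\sigma$ of $F$, the Jacobian has determinant $\det(\varphi)^{\dim\sigma}\det\sigma(\jac\varphi)^{-1}$, as one checks on generators using the chain rule. The Jacobian gives the action on the $1$-chains of a wedge of circles, and the action on $0$-chains is trivial. So we may take
$$\Gamma_g^1=\{\varphi\in\Gamma_g:\det\varphi=1\text{ and }g(\jac\varphi)=1\text{ in }G^{ab}\},$$
which has index at most $2|G|^{n+1}$ in $\Gamma$.

\subsection{Representations of free groups with small orbits}

The composition factors of a row are representations of $F_B$ that are permuted by $\Aut(F_B)$. We begin by showing that a small orbit forces a small image. The first lemma is in the spirit of the Alon--Roichman theorem \cite{AR}. Related redundancy results, for rank polynomial in the dimension, are in \cite{CDM}.

\begin{lemma}\label{halving}
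Let $U$ be a unitary representation of $F_B$ with $\dim U<2^r$ and $|B|>2r$. Some basis of $F_B$ contains $r$ elements whose common fixed space is $U^{F_B}$.
\end{lemma}

\pf Choose a basis and elements $b_1,\dots,b_r$ of it whose common fixed space has the least possible dimension $d$. Suppose another basis element $b$ does not fix this space pointwise. Then $H=\langle b_1,\dots,b_r,b\rangle$ has $\dim U^H<d$. Let $c_1,\dots,c_r$ be further basis elements, and put $U_0=(U^H)^\perp$.

We choose $h_i\in H$ successively so that $U_i=U_{i-1}\cap U^{c_ih_i}$ has at most half the dimension of $U_{i-1}$. If $P$ is the orthogonal projection onto $U_{i-1}$, then
$$\dim(U_{i-1}\cap U^{c_ih})\le\big\|\tfrac12(1+c_ih)P\big\|_{HS}^2=\tfrac12\big(\dim U_{i-1}+\operatorname{Re}\tr(c_ihP)\big).$$
The last term has average zero over the closure of the image of $H$. So it is less than $1$ for some $h\in H$, which suffices since dimensions are integers.

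Now $U_r=0$, so the common fixed space of the $c_ih_i$ has dimension at most $\dim U^H<d$. These elements are part of a basis, a contradiction. $\square$

\begin{lemma}\label{gap}
Let $|B|\ge m$ and let $\tau$ be a unitary representation of $F_B$ of dimension less than $2^{3k/2}$. If its $\Aut(F_B)$-orbit contains at most $D\le2^L$ isomorphism classes, then
$$|\tau(F_B)|\le D^{1/(|B|-4k-1)}\le2^k.$$
\end{lemma}

\pf Apply Lemma \ref{halving} to $\End(\tau)$. After twisting $\tau$ by an automorphism, there is a set $B_0\subseteq B$ of size $3k$ such that $\tau(F_{B_0})$ and $\tau(F_B)$ have the same commutant.

Let $B_0\subseteq B_1\subseteq B$ with $|B_1|\le4k+1$, and twist $\tau$ by the automorphisms $\prod_{y\in B\setminus B_1}r_y(w_y)$ with $w_y\in F_{B_1}$. An isomorphism between two twists commutes with $\tau(F_{B_0})$, hence with $\tau(F_B)$. So isomorphic twists are equal, and $|\tau(F_{B_1})|^{|B|-4k-1}\le D$.

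Starting from $B_0$, add letters one at a time as long as they enlarge the image. Each addition at least doubles the order, so there are at most $k$ of them. At the end $\tau(F_{B_1})=\tau(F_B)$. $\square$

\medskip
To reach non-unitary representations we use traces that are constant along a coset; compare \cite{AG}.

\begin{lemma}\label{trace}
Let $Y$ be a set of $2k+1$ letters disjoint from $B$. Let $\tau$ be a representation of $F_{B\cup Y}$ of dimension at most $2^k$ whose isomorphism class has finite orbit under $\Aut(F_{B\cup Y})$. Then every element of some finite index normal subgroup of $F_B$ acts unipotently.
\end{lemma}

\pf Let $N$ be the kernel of the action on the orbit. Fix $y\in Y$ and let $K=\{w\in F_B:r_y(w)\in N\}$. Since $N$ is normal,
$$\tr\tau(pw^j)=\tr\tau(p)$$
for all $w\in K$, all integers $j$, and all primitive elements $p$ of $F_Y$. Let $e$ be the spectral projection of $\tau(w)$ for the eigenvalues other than $1$. It is a polynomial in $\tau(w)$ whose coefficients sum to zero, so $\tr(\tau(p)e)=0$.

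For $J\subseteq Y$, let $u_J$ be the product of the letters of $J$ in some order. If $J\ne J'$, some letter occurs exactly once in $u_J^{-1}u_{J'}$, so this element is primitive. Hence $\tr(\tau(u_J)^{-1}\tau(u_{J'})e)$ is the rank of $e$ when $J=J'$ and is zero otherwise. If $e\ne0$, the $2^{2k+1}$ matrices $\tau(u_J)e$ would be linearly independent, which is impossible. $\square$

\subsection{Bounding the composition factors of a row}

These lemmas apply only to composition factors of low dimension. We extend them to all composition factors by showing that anything which happens in one row happens in many rows at once.

\begin{lemma}\label{spread}
Let $V$ be a representation of $\Gamma$, let $X=A\sqcup B$, and consider the rows $r_x$ with $x\in A$ and alphabet $B$. Divide the irreducible representations of $F_B$ into good and bad ones, the trivial one being good. Assume that all constituents of $\pi^*\otimes\pi'$ are good whenever $\pi$ and $\pi'$ are good and each is trivial or a composition factor of a row. If a row has a bad composition factor, then it has one of dimension at most $(\dim V)^{2/|A|}$.
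\end{lemma}

\pf For $J\subseteq A$ put $r_J(w)=\prod_{x\in J}r_x(w)$. If $x_0\in J$, the automorphism sending $x$ to $xx_0^{-1}$ for $x\in J\setminus x_0$ conjugates $r_{x_0}$ to $r_J$. So the total dimension $\beta$ of the bad composition factors of $r_J$ is the same for all nonempty $J$.

A composition factor of $V$ under $\prod_{x\in A}r_x(F_B)$ has the form $T=\boxtimes_{x\in A}\tau_x$. Let $b(T)$ be the number of bad $\tau_x$. Then
$$|A|\,\beta=\sum_Tb(T)\dim T.$$
Suppose $\tau_x$ is bad and $x\notin J$. Under $r_J\times r_x$, the composition factors of $T$ have the form $\pi\boxtimes\tau_x$. If $\pi$ is good, then every constituent $\pi'$ of $\pi\otimes\tau_x$ is bad. Indeed, tensor products of semisimple representations are semisimple in characteristic zero, so $\tau_x$ occurs in $\pi^*\otimes\pi'$.

Thus the bad dimensions of $T$ under $r_J$ and under $r_{J\cup x}$ add up to at least $\dim T$. Averaging over all $J\subseteq A$ gives $\beta\ge\frac12\sum_{b(T)>0}\dim T$. Hence some $T$ has $b(T)\ge|A|/2$, and one of its bad factors has dimension at most $(\dim T)^{2/|A|}$. $\square$

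\begin{proposition}\label{types}
Let $V$ be a representation of $\Gamma$ with $\dim V\le2^L$, and let $m\le|B|\le n-m$.
\begin{enumerate}
\item A finite index normal subgroup of $F_B$ acts unipotently on $V$ in every row with alphabet $B$.
\item Let $\boxtimes_i\tau_i$ be a composition factor of $V$ under the product of any set of rows with alphabet $B$. Then $\bigcap_i\ker\tau_i$ has index at most $(\dim V)^{1/(|B|-4k-1)}\le2^k$ in $F_B$.
\end{enumerate}
\end{proposition}

\pf Add a set $Y$ of $2k+1$ letters to $B$. At least $m/2$ letters remain. By Lemma \ref{trace}, the elements of some finite index normal subgroup $K\subseteq F_B$ act unipotently on all composition factors of dimension at most $2^k$ of a row with alphabet $B\cup Y$. Call a representation of $F_{B\cup Y}$ good if all elements of $K$ act unipotently. Since $(\dim V)^{4/m}\le2^k$, Lemma \ref{spread} shows that there are no bad factors. With Kolchin's theorem this proves part 1.

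The composition factors of a row with alphabet $B$ now have finite image, so they are unitary. Call a representation of $F_B$ good if its dimension is at most $2^k$. By Lemma \ref{gap} a good composition factor is small, so its dimension is in fact at most $2^{k/2}$. Hence Lemma \ref{spread} applies again, and all factors are good. Part 2 follows by applying Lemma \ref{gap} to $\bigoplus_i\tau_i$, which has dimension at most $2n\cdot2^k$ and an orbit of size at most $\dim V$. $\square$

\begin{corollary}\label{abelianization}
Suppose $(\dim V)^2\le2^L$ and $m\le|B|\le n-m$. Let $K$ be a finite index characteristic subgroup of $F_B$ with $r_x(K)$ unipotent, and let $\fr=\Lie_V(r_x(F_B))$. The surjection
$$H_1(K;\C)=\bigoplus_{\sigma\in\operatorname{Irr}(F_B/K)}\sigma^*\otimes H_1(F_B;\sigma)\longrightarrow\fr/[\fr,\fr]$$
induced by $w\mapsto\log r_x(w)$ kills every summand for which $\sigma$ is not small.
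\end{corollary}

\pf The map is equivariant for conjugation by $F_B$, and its target is a subquotient of $\End(V)$. Apply Proposition \ref{types} to $\End(V)$. $\square$

\section{Finite type representations}\label{finite}

Throughout this section we divide $X$ into four \emph{blocks} $X_1,\dots,X_4$ of size $m$ or $m+1$. We will use one probabilistic estimate twice. Suppose a subgroup of a group of order at most $2^k$ is built in at least $m-1$ steps, and that until some goal is reached each step enlarges it with conditional probability at least $1/2$. Comparison with a binomial distribution shows that the goal is missed with probability at most
\begin{equation}\label{prob}
2^k(3/4)^{m-1}\le\varepsilon^2/4.
\end{equation}

\subsection{Twisted permutation representations}

The group $\Gamma$ acts on $\Hom(F,G)$ by $\varphi g=g\circ\varphi^{-1}$. For a finite group $G$ and a character $\chi\colon G\to\C^\times$, let $M(G,\chi)$ be the unitary representation with orthonormal basis $\{\delta_g:g\in\Hom(F,G)\}$ and action
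$$\varphi\,\delta_g=\chi\big((\varphi g)(\jac\varphi)\big)\,\delta_{\varphi g}.$$
In particular
\begin{equation}\label{model}
r_x(w)\delta_g=\delta_{r_x(w)g},\qquad\ell_x(w)\delta_g=\chi(g(w))\,\delta_{\ell_x(w)g}.
\end{equation}

\begin{lemma}\label{cong}
If $|G|\le q$, then $\Gamma[q]$ acts trivially on $M(G,\chi)$ and on $\det$.
\end{lemma}

\pf An element $\varphi\in\Gamma[q]$ fixes every $g$. Fox derivatives with values in $\mathbb F_3[F/N_q]$ are additive on $N_q$, so they vanish on $[N_q,N_q]N_q^3$. Hence the Jacobian of $\varphi$ is the identity over $\mathbb F_3[F/N_q]$. It follows that $\det\varphi=1$ and that $\jac\varphi$ is trivial in $(F/N_q)^{ab}$. $\square$

\subsection{Unitary representations}

\begin{theorem}\label{unitary}
Every irreducible unitary representation $V$ of $\Gamma$ with $\dim V\le2^L$ occurs in $M(G,\chi)$ or $M(G,\chi)\otimes\det$, for some $\chi$ and some $G$ of order at most $(\dim V)^{3/(2n)}$.
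\end{theorem}

We find $G$ by looking for the largest finite group seen by the rows. This is a nonabelian version of the rank of a representation of $GL_n(\mathbb F_q)$ studied by Gurevich and Howe \cite{GH}. We then build approximate images of the vectors $\delta_g$ and correct them using property (T).

\medskip
\pf There are four steps.

\step{Step 1: Define the group and some projections.} Let $I$ and $B$ be disjoint sets of letters with $m\le|B|\le n-m$. A \emph{type} is an irreducible constituent $\boxtimes_{x\in I}\tau_x$ of $V$ under $\prod_{x\in I}r_x(F_B)$. Its \emph{kernel} is $\bigcap\ker\tau_x$. By Proposition \ref{types} we can choose $I$, $B$ and a type whose kernel has the largest possible index. Let $G$ be the quotient.

For any $I$ and $B$ as above and any surjection $g\colon F_B\to G$, let $P_I(g)$ be the orthogonal projection onto the sum of the types with kernel $\ker g$. These projections have the following properties.
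\begin{itemize}
\item[(P1)] $\varphi P_I(g)\varphi^{-1}=P_I(\varphi g)$ for $\varphi\in\Aut(F_B)$.
\item[(P2)] If $B'\supseteq B$ is another allowed alphabet, $P_I(g)$ is the orthogonal sum of the $P_I(\tilde g)$ over the extensions $\tilde g\colon F_{B'}\to G$ of $g$.
\item[(P3)] If $x\notin I\cup B$ and $w\in\ker g$, then $r_x(w)$ and $\ell_x(w)$ fix $\im P_I(g)$ pointwise.
\item[(P4)] If $I,J,B$ are disjoint and $g,g'$ are surjections from $F_B$, then $P_I(g)$ and $P_J(g')$ commute. Their product is zero unless $\ker g=\ker g'$.
\item[(P5)] With $\tilde g$ as in (P2), let $J$ be a block contained in $B'\setminus B$. Then $\|\xi-P_J(g)\xi\|\le\varepsilon\|\xi\|$ for all $\xi\in\im P_I(\tilde g)$.
\end{itemize}

Property (P1) is clear. For (P2), suppose a type on $B'$ contains a type with kernel $\ker g$ when restricted to $B$. Its image has a subgroup surjecting onto $G$. By maximality the whole image is $G$, and $F_B$ maps onto it. Different extensions of $g$ have different kernels, so (P2) follows. If (P3) failed for $r_x$, adding $x$ to $I$ would give a kernel of larger index. Inverting $x$ gives the statement for $\ell_x$. Property (P4) follows from (P3).

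For (P5), let $u=\prod_{x\in J}r_x(w_x)$ with $w_x\in F_B$. If all $g(w_x)=1$, then $u\xi=\xi$ by (P2) and (P3). Otherwise $u\xi\perp\xi$ by (P1) and (P2). So a unit vector $\xi$ generates the regular representation of $G^J$, as the basis vector at the identity. A type in it with kernel larger than $\ker g$ is fixed by $\langle h\rangle^J$ for some $h\ne1$ in $G$. The projection of $\xi$ to the vectors fixed by $\langle h\rangle^J$ has squared norm at most $2^{-m}$, and $|G|2^{-m}\le\varepsilon^2$.

\step{Step 2: Find a vector concentrated at one homomorphism.} Write $\xi\approx\xi'$ if $\|\xi-\xi'\|=O(\varepsilon)$. Every chain of approximations below has bounded length, so all implied constants are absolute.

Call $g\in\Hom(F,G)$ \emph{generic} if it is surjective on each $F_{X_a}$, and then put $P_a(g)=P_{X_a}(g|_{X\setminus X_a})$. By (P2) and (P3):
\begin{itemize}
\item[(P6)] If $x\notin X_a$ and $w\in\ker g$ is a word in $X\setminus(X_a\cup x)$, then $r_x(w)$ and $\ell_x(w)$ fix $\im P_a(g)$ pointwise.
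\end{itemize}

Say that a unit vector $\xi$ is \emph{at $g$} if $P_a(g)\xi\approx\xi$ for all four $a$. It is enough to know this for two values $a$ and $b$. Indeed, for a third value $c$, property (P5) shows that $\xi$ is approximately fixed by both
$$P_{X_c}(g|_{X\setminus(X_a\cup X_c)})\quad\text{and}\quad P_{X_c}(g|_{X\setminus(X_b\cup X_c)}),$$
and by (P2) their product is $P_c(g)$.

Now take the type that defined $G$. Discarding rows and letters and permuting $X$, we may assume that $I\subseteq X_3$ and $B\subseteq X_4$. Using (P2), and then (P1) for transvections with alphabet $X_4$, we get a homomorphism $g\colon F_{X\setminus X_3}\to G$ that is surjective on each of its three blocks, and a unit vector $\xi\in\im P_I(g)$. Proposition \ref{types} for this alphabet gives $|G|\le(\dim V)^{3/(2n)}$.

For $h\in G^{X_3}$, let $g_h$ be the corresponding extension of $g$ to $F$. For $\{a,a'\}=\{1,2\}$ put
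$$R_a=P_{X_a}(g|_{X_{a'}\cup X_4}),\qquad Q_a(h)=P_{X_a}(g_h|_{X_3\cup X_4}),\qquad Q_a=\sum_hQ_a(h).$$
By (P2) we have $R_a\le Q_a$ and $R_aQ_a(h)=P_{X_a}(g_h|_{X\setminus X_a})$. By (P5) we have $R_a\xi\approx\xi$. By (P4) the vectors
$$\xi_h=Q_1(h)Q_2(h)\xi=Q_1(h)Q_2\xi=Q_2(h)Q_1\xi$$
are orthogonal with sum $Q_1Q_2\xi\approx\xi$. Moreover
$$\sum_h\|(1-R_a)\xi_h\|^2\le\|(1-R_a)Q_{a'}\xi\|^2=O(\varepsilon^2).$$
So some $\xi_h$, once normalized, is approximately fixed by both $R_1Q_1(h)$ and $R_2Q_2(h)$. Transvections with indices in $X_3$ and alphabet $X_4$ change $h$ to any value we like. We obtain a vector at a generic $g_0$ such that $g_0(x_0)=g_0(x_1)=1$ for two letters $x_0,x_1\in X_3$.

Next we find $\chi$. Put $c_x(w)=\ell_x(w)r_x(w)$.
\begin{itemize}
\item[(P7)] Let $g$ be generic with $g(x)=g(x')=1$, and let $X_a$ and $X_b$ be distinct blocks containing neither $x$ nor $x'$. Then $c_x(w)$ and $c_{x'}(w)$ agree on $\im P_a(g)$ for all $w\in F_{X_b}$.
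\end{itemize}
Indeed, both preserve this space, and they are conjugate by an element of $\SAut(F_{\{x,x'\}})$, which acts trivially on it by (P6).

The group $c_{x_0}(F_{X_4})$ commutes with $P_1(g_0)$ and $P_2(g_0)$. So we may replace our vector by one of its normalized isotypic components for this group, and it is still at $g_0$. On $\im P_1(g_0)$ this group acts through $g_0$, by (P6). The action is abelian by (P7), since $c_{x_0}$ and $c_{x_1}$ commute. We therefore have a vector $\xi_0$ at $g_0$ and a character $\chi$ of $G$ with
\begin{equation}\label{chi}
c_{x_0}(w)\xi_0=\chi(g_0(w))\,\xi_0\qquad(w\in F_{X_4}).
\end{equation}

\step{Step 3: Move the vector around.} Suppose that generic $g$ and $g'$ differ only on $X_a$. A \emph{transport} from $g$ to $g'$ is an element $t=\prod_{x\in X_a}r_x(w_x)$ with $tg=g'$, where all $w_x$ lie in $F_{X_b}$ for one $b\ne a$. Transports exist for every such $b$.

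If $\xi$ is at $g$, then $t\xi$ is at $g'$, by (P1) for the two remaining blocks. Two choices of $t$ give approximately the same vector, by (P6) for a block that neither uses.

For generic $g$, define $\xi_g$ by transporting $\xi_0$ from $g_0$ to $g$ one block at a time. Transports in two different blocks commute if both use a third block as alphabet. Transports in the same block with the same alphabet compose to a transport. Hence $t\xi_g\approx\xi_{tg}$ for every transport $t$.

Call $g$ \emph{$x$-generic} if it is still surjective on each block after the letter $x$ is deleted. We claim that for such $g$, and for $w$ a word in a single block not involving $x$,
\begin{equation}\label{approx}
r_x(w)\xi_g\approx\xi_{r_x(w)g},\qquad\ell_x(w)\xi_g\approx\chi(g(w))\,\xi_{\ell_x(w)g}.
\end{equation}
By (P6) we may replace $w$ by a word with the same image under $g$ in any block not containing $x$. Then $r_x(w)$ is a transport, which proves the first formula.

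Fix $x$. The second formula passes from one $x$-generic $g$ to any other that differs from it in a single block. To see this, take $w$ and the alphabet of the transport in a block that is unchanged and does not contain $x$. The transport then commutes with $\ell_x(w)$. So it suffices to check the formula for one $g$.

If $g(x)=1$, then $\ell_x(w)g=r_x(w^{-1})g$, and the second formula is equivalent to $c_x(w)\xi_g\approx\chi(g(w))\xi_g$. For $x=x_0$ this holds at $g_0$ by \eqref{chi}, so the second formula holds at every $x_0$-generic $g$. For any other $x$, choose a generic $g$ with $g(x)=g(x_0)=1$ and apply (P7). This proves \eqref{approx}.

\step{Step 4: Apply property (T).} Define $\Theta\colon M(G,\chi)\to V$ by $\Theta\delta_g=\xi_g$ for generic $g$ and $\Theta\delta_g=0$ otherwise. For each $x$, all but a proportion $\varepsilon^2$ of the $g$ are $x$-generic, by \eqref{prob}. Comparing \eqref{model} with \eqref{approx} gives
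$$\|s\Theta-\Theta s\|_{HS}=O(\varepsilon)\|\Theta\|_{HS}$$
for every Nielsen transvection $s$. Since $\varepsilon$ is exponentially small in $n$, Theorem \ref{T} provides a nonzero $\SAut(F)$-equivariant map $M(G,\chi)\to V$. Decomposing the space of such maps under $\Gamma/\SAut(F)$ finishes the proof. $\square$

\subsection{Representations with semisimple transvections}

The next proposition is a nonlinear use of the angle method of Dymara--Januszkiewicz \cite{DJ} and Ershov--Jaikin-Zapirain \cite{EJ}. The angle estimate comes from Proposition \ref{types}.

\begin{proposition}\label{unitarize}
Let $V$ be a representation of $\Gamma$ with $(\dim V)^2\le2^L$. If every row whose alphabet has at most $n-m$ letters has finite image, then $V$ has an invariant positive definite Hermitian form.
\end{proposition}

\pf Read the block indices modulo $4$. Let $H_a$ be generated by the left and right rows with index in $X_a$ and alphabet $X_{a+1}$. Define $N_a$ in the same way with alphabet $X_{a+1}\cup X_{a+2}$. Taking commutators shows that the $H_a$ generate $\SAut(F)$. The groups $H_a$ and $H_{a+2}$ commute, and $H_{a+1}$ normalizes $N_a\supseteq H_a$. So any two of the $H_a$ generate a group with finite image.

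Let $\mathcal Y$ be the symmetric space of positive definite Hermitian forms on $V$. It is complete and CAT(0). The fixed sets $\mathcal Y_a$ of the $H_a$ are totally geodesic, and any two of them meet.

We claim that they meet almost orthogonally: at $p\in\mathcal Y_a\cap\mathcal Y_b$, a unit vector tangent to one and normal to the intersection has inner product at most $\varepsilon$ with any unit vector tangent to the other. The tangent spaces consist of the self-adjoint elements of $\End(V)^{H_a}$ and $\End(V)^{H_b}$, with the Hilbert--Schmidt norm defined by $p$. So the claim is clear for commuting groups, and by symmetry we may assume $b=a+1$.

Let $\Pi$ be the projection onto $\End(V)^{H_a}$. Let $v$ be fixed by $H_{a+1}$ and orthogonal to the vectors fixed by both groups. Then $v$ is orthogonal to $\End(V)^{N_a}$. For $u=\prod_{y\in X_{a+1}}r_y(w_y)$ with $w_y\in F_{X_{a+2}}$ we have
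$$\|\Pi v\|^2=\langle u\Pi u^{-1}v,v\rangle.$$
Choose the $w_y$ independently and uniformly modulo a sufficiently deep finite index normal subgroup.

Consider a nontrivial $N_a$-isotypic component of $\End(V)$. By Proposition \ref{types}, the rows act on it through a common quotient $Q$ of $F_{X_{a+1}\cup X_{a+2}}$ of order at most $2^k$. The projection $u\Pi u^{-1}$ preserves the component, and vanishes on it if the elements $yw_y$ generate $Q$. They do so as soon as the subgroup they generate contains the image of $F_{X_{a+2}}$. Until then, each new $yw_y$ enlarges that subgroup with probability at least $1/2$. Averaging over $u$ and using \eqref{prob} gives $\|\Pi v\|\le\varepsilon\|v\|$, which proves the claim.

Let $\pi_a$ be the nearest point projection to $\mathcal Y_a$. Take $y\in\mathcal Y_a$, and let $p$ be the point of $\mathcal Y_a\cap\mathcal Y_b$ nearest to $y$. If it is nondegenerate, the triangle $p,y,\pi_by$ has a right angle at $\pi_by$ and an angle with cosine at most $\varepsilon$ at $p$. Adding the CAT(0) cosine inequalities at these two vertices gives $d(p,\pi_by)\le\varepsilon\,d(p,y)$. Hence $d(\pi_by,\mathcal Y_a)\le2\varepsilon\,d(y,\mathcal Y_b)$. Since $\pi_b$ is $1$-Lipschitz, for arbitrary $y\in\mathcal Y$ we get
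$$d(\pi_by,\mathcal Y_a)\le d(y,\mathcal Y_a)+2\varepsilon\big(d(y,\mathcal Y_a)+d(y,\mathcal Y_b)\big).$$
So $\pi_4\pi_3\pi_2\pi_1$ multiplies $\max_ad(y,\mathcal Y_a)$ by $O(\varepsilon)$. Its iterates converge to a point fixed by $\SAut(F)$. Averaging over $\Gamma/\SAut(F)$ gives the required form. $\square$

\begin{theorem}\label{finitetype}
Let $V$ be a representation of $\Gamma$ of dimension at most $2^{n^2/3000}$. If a Nielsen transvection acts semisimply on $V$, then $\Gamma[q]$ acts trivially for $q=(\dim V)^{3/(2n)}$.
\end{theorem}

\pf By Proposition \ref{types} the transvection has finite order. Suppose that a row $r_x$ with $|B|=n-m$ has infinite image. By Corollaries \ref{dense} and \ref{abelianization}, $\fr/[\fr,\fr]$ has a quotient $H_1(F_B;\sigma)$ with $\sigma$ small. The resulting map from $H_1(K;\C)$ is contraction with a nonzero vector $v\in\sigma$.

Choose a primitive element $y\in F_B$ with $\sigma(y)=1$. A power $y^N\in K$ maps to $N$ times the nonzero cycle $y\otimes v$. So $r_x(y)$ has infinite order. This is a contradiction, since it is conjugate to a Nielsen transvection.

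Thus Proposition \ref{unitarize} applies. Now use Theorem \ref{unitary} and Lemma \ref{cong} on each irreducible summand. $\square$

\section{Algebraic parts}\label{algebraic}

Steinberg \cite{St} proved superrigidity for $SL_n(\Z)$ by taking logarithms of elementary matrices and computing with their relations. We follow that plan, along with the familiar device from Steinberg groups of rewriting an elementary matrix using an unused index. There are two new difficulties. The rows are only known to be nilpotent rather than abelian, and they are twisted by a finite group.

\subsection{The Lie algebras of the rows}

Let $\rho$ be a representation of a finite index subgroup $\Lambda\subseteq\Gamma$. We now let the basis $X$ vary. Suppose $K$ is a finite index characteristic subgroup of $F$, write $K_B=K\cap F_B$, and suppose that $r_x(K_B)$ lies in $\Lambda$ and acts unipotently, for every basis and all $|B|\le n-m$.

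Put $a_x(w)=\log\rho(r_x(w))$. Let $\fr_x^i(B)$ be the $i$th term of the lower central series of $\Lie_\rho(r_x(F_B))$. It is spanned by the $a_x(w)$ with $w$ in the $i$th lower central subgroup $\gamma_iK_B$. Let $\fu_x^i(B)$ be the sum of $\fr_x^i(B)$ and its analog for $\ell_x$. A left row is a right row for the basis with $x$ inverted, so statements about right rows in all bases apply to both.

A transvection by an element of $\gamma_iK_B$ acts trivially on $F_B/\gamma_iK_B$. Therefore, for $z\in B$ and $x\notin B$,
\begin{equation}\label{brackets}
[\fu_z^i(B\setminus z),\fu_x^j(B)]\subseteq\fu_x^{i+j-1}(B),\qquad[\fu_x^i(B),\fu_x^j(B)]\subseteq\fu_x^{i+j}(B).
\end{equation}
The leading term is given by Fox calculus. For $w\in\gamma_iK_{B\setminus z}$ and $u\in K_B$,
\begin{equation}\label{fox}
[a_z(w),a_x(u)]\equiv a_x\Big(\frac{\partial u}{\partial z}\,z\cdot w\Big)\pmod{\fr_x^{i+1}(B)},
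\end{equation}
where $\Z[F_B]$ acts on $\gamma_iK_B/\gamma_{i+1}K_B$ by conjugation. Indeed, the right side is the change in $a_x(u)$ under $z\mapsto zw$, and the higher terms in the logarithm of this substitution do not contribute. For $i\ge2$ they have higher degree. For $i=1$ they vanish on $H_1(K_B)$, because the substitution fixes the classes of all conjugates of $w$.

Put $h=2k$. We say that $\rho$ is \emph{controlled} if there is a $K$ as above such that, for every basis and every row with $m\le|B|\le n-m$:
\begin{enumerate}
\item $\fr_x^{h+1}(B)=0$.
\item There is a normal subgroup $R\supseteq K_B$ of index at most $2^h$ in $F_B$ such that $H_1(K_B;\C)\to\fr_x^1(B)/\fr_x^2(B)$ factors through $H_1(R;\C)$.
\end{enumerate}
Call an element of $\fu_x^i(B)$ with $|B|\le2h+1$ a \emph{short element} of degree $i$, index $x$ and alphabet $B$.

\begin{lemma}\label{short}
Suppose $\rho$ is controlled.
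\begin{enumerate}
\item For $|B|\le n-m$, every element of $\fu_x^i(B)$ is a sum of short elements of degree $i$ and index $x$.
\item If $|B|=m$ and $A\subseteq B$ has $2h+1$ letters, then
$$\fu_x^i(B)\subseteq\sum_{z\in A}[\fu_z^i(B\setminus z),\fu_x^1(A)].$$
\end{enumerate}
\end{lemma}

\pf It suffices to treat right rows, and in part 1 we may enlarge $B$ so that $|B|\ge m$. By descending induction on $i\le h$ we may work modulo $\fr_x^{i+1}(B)$.

Choose $T\subseteq B$ of size at most $h$ that generates $F_B/R$. The space $H_1(R;\C)$ is the cycle space of the Cayley graph of $F_B/R$, and the edges labeled by $T$ form a connected spanning subgraph. So it is spanned by classes from the groups $K_{T\cup y}$ with $y\in B$. Taking iterated commutators, we see that $\fr_x^i(B)/\fr_x^{i+1}(B)$ is spanned by the $a_x(w)$ with $w\in\gamma_iK_{T\cup Y}$ and $|Y|\le h$. This proves part 1.

For part 2, choose $T$ greedily starting with the letters of $A$, so that $F_{T\cap A}$ and $F_A$ have the same image in $F_B/R$. Given $w$ as above, pick $z\in A\setminus(T\cup Y)$, and pick $v\in F_{T\cap A}$ with $zv^{-1}\in R$. Take $N\ge1$ with $u=(zv^{-1})^N\in K_A$. Then $\partial u/\partial z=N$ in $\Z[F_B/R]$.

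By condition 2 of the definition, the map from $\gamma_iK_B/\gamma_{i+1}K_B$ to $\fr_x^i(B)/\fr_x^{i+1}(B)$ factors through the free Lie algebra on $H_1(R;\C)$, where $R$ acts trivially. So \eqref{fox} gives $[a_z(v^{-1}wv),a_x(u)]\equiv Na_x(w)$. $\square$

\subsection{A filtration by ideals}

For a basis $X$, let $\fj^i$ be the span of the brackets of two short elements whose degrees add up to at least $i+1$. If $\rho$ is controlled, then $\fj^{2h}=0$, and $\fj^1$ contains every $\fu_x^1(B)$ by Lemma \ref{short}. The point of the next proposition is that longer brackets are never needed.

\begin{proposition}\label{ideals}
Suppose $\rho$ is controlled.
\begin{enumerate}
\item Let $E\subseteq X$ have at most $m$ letters. Then $\fj^i$ is spanned by those of its defining brackets $[d,c]$ in which the index of $d$ is outside $E$, and either the index of $c$ is outside $E$ or the alphabet of $c$ is disjoint from $E$.
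\item $\fj^i$ does not depend on the basis, and it is an ideal of $\Lie_\rho(\Gamma)$.
\item If $\theta$ is a short element of degree $2$, then $[\theta,\fj^i]\subseteq\fj^{i+1}$.
\end{enumerate}
\end{proposition}

\pf Let $\alpha$ and $\beta$ be short elements with indices $x,y$ and degrees $a,b$. Choose a set $A$ of $2h+1$ letters that avoids $E$, $x$, $y$ and both alphabets. By Lemma \ref{short}, $\alpha$ is a sum of brackets $[d,c]$ with $d\in\fu_z^a(B\setminus z)$ and $c\in\fu_x^1(A)$, where $z\in A$ and $|B|=m$. We have
$$[[d,c],\beta]=[[d,\beta],c]+[d,[c,\beta]].$$
By \eqref{brackets}, $[d,\beta]$ lies in a space $\fu_z^{a+b-1}$ and $[c,\beta]$ lies in a space $\fu_y^b$, with alphabets of fewer than $n-m$ letters. Break all the entries into short elements. The first term then has the required form.

To each piece of the second term apply the same procedure again, now rewriting the entry of index $y$ and keeping the entry of index $z$. Each resulting bracket either has both indices outside $E$, or has one index outside $E$ and the other alphabet disjoint from $E$. The total degree is preserved throughout. This proves part 1.

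For part 2, inverting a letter does not change $\fj^i$. So it suffices to compare $X$ with the basis $X'$ in which $y$ is replaced by $y'=yx^{\pm1}$. Apply part 1 to $X'$ with $E=\{x,y'\}$. The entries of the brackets come from three kinds of rows for $X'$.
\begin{itemize}
\item A row with index outside $E$ is contained in a row for $X$.
\item So is a row with index $y'$ and alphabet disjoint from $E$.
\item Consider a row with index $x$ and alphabet $C$ disjoint from $E$. Its element given by $w\in\gamma_jK_C$ moves $x$, and multiplies $y$ by a conjugate of $w^{\pm1}$. So it lies in the semidirect product of $r_y(\gamma_jK_{C\cup x})$ with $r_x(\gamma_jK_C)$ or $\ell_x(\gamma_jK_C)$. Its logarithm lies in $\fu_y^j(C\cup x)+\fu_x^j(C)$.
\end{itemize}
Hence $\fj^i$ for $X'$ is contained in $\fj^i$ for $X$, and by symmetry they are equal. Conjugation by $\rho(\lambda)$ carries $\fj^i$ for $X$ to $\fj^i$ for $\lambda X$. So $\fj^i$ is invariant under $\rho(\Lambda)$ and under its Zariski closure, and it is an ideal.

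For part 3, apply part 1 with $E$ consisting of the index and the alphabet of $\theta$. For each entry $e$ of one of the resulting brackets, one of the inclusions in \eqref{brackets} applies to $[\theta,e]$. It shows that $[\theta,e]$ lies in a row, in degree greater than that of $e$. Now use the Jacobi identity. $\square$

\subsection{Simple factors of the Zariski closure}

For a representation $\tau$ of $F$ with finite image, let $\eta_\tau$ denote the action of a finite index subgroup of $\Gamma$ on $H_1(F;\tau)$.

\begin{proposition}\label{simple}
Let $\fs$ be a simple complex Lie algebra with $\dim\fs\le2^k$. Let $\rho\colon\Lambda\to\Aut(\fs)$ satisfy $\Lie_\rho(\Gamma)=\fs$ and $([\Gamma:\Lambda]\dim\fs)^2\le2^L$. Then there is a unique small representation $\sigma$ of $F$ such that $\Lie_{\eta_\sigma\oplus\rho}(\Gamma)$ is the graph of an isomorphism $\fsl(H_1(F;\sigma))\to\fs$.
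\end{proposition}

\pf Uniqueness follows from Corollary \ref{dense}. For existence, let $V=\Ind_\Lambda^\Gamma\rho$ and let $\kappa$ be the Killing form of $\fs$.

\step{Step 1: Show that $\rho$ is controlled.} All bases are equivalent under $\Gamma$, so Proposition \ref{types} for $V$ provides a subgroup $K$ that works for all of them. Fix a row with $m\le|B|\le n-m$ and write $\fr^i=\fr_x^i(B)$.

By Corollaries \ref{dense} and \ref{abelianization}, $\fr^1/\fr^2$ is a direct sum of modules $H_1(F_B;\sigma)$ with $\sigma$ small, as a module for a finite index subgroup of $\Aut(F_B)$. The sum of the distinct $\sigma$ that occur has dimension at most $\dim\fs$. Its isomorphism class is fixed by $\Lambda\cap\Aut(F_B)$. By Lemma \ref{gap} its kernel $R$ has index at most $2^k$, which gives condition 2.

The module $\fr^{k+1}/\fr^{k+2}$ is a quotient of $(\fr^1/\fr^2)^{\otimes(k+1)}$. So under $\prod SL(H_1(F_B;\sigma))$ each of its constituents is a tensor product of Schur functors of total degree $k+1$. A Schur functor of degree $j\le r/2$ evaluated on $\C^r$ has dimension at least $\binom rj\ge2^j$. Since $\dim\fs<2^{k+1}$, there are no constituents. As $\fr^1$ is nilpotent, $\fr^{k+1}=0$.

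\step{Step 2: Show that the rows are abelian.} If $\fj^1=0$, then the rows with $|B|\le n-m$ have finite image on $V$. Proposition \ref{unitarize} and Theorem \ref{unitary} would then make the image of $\rho$ finite. So $\fj^1\ne0$.

The last nonzero $\fj^i$ is an ideal, so it equals $\fs$. By part 3 of Proposition \ref{ideals}, short elements of degree $2$ are central, hence zero. Thus $\fj^1=\fs$ and all $\fu_x^2(B)$ vanish.

\step{Step 3: Compute the Killing form on small sets of letters.} Let $\eta$ be the sum of the $\eta_\sigma$ over all small $\sigma$. For $S\subseteq X$ with $2k<|S|\le m$, put $\fg_S=\Lie_{\eta\oplus\rho}(\Aut(F_S))$.

Suppose $\alpha\in\fg_S$ has $\eta(\alpha)=0$. Let $B\supseteq S$ with $m\le|B|\le n-m$, and let $z\notin B$. By Steps 1 and 2, $\fu_z^1(B)$ is a sum of modules $H_1(F_B;\sigma)$ with $\sigma$ small, and each of these embeds in $\eta$. So $\rho(\alpha)$ commutes with every short element whose index is outside $S$. By part 1 of Proposition \ref{ideals}, $\fs$ is spanned by brackets $[d,c]$ with $d$ such an element. Since
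$$\kappa(\rho(\alpha),[d,c])=\kappa([\rho(\alpha),d],c)=0,$$
we get $\rho(\alpha)=0$. So $\fg_S$ acts faithfully through $\eta$.

For any $\sigma$, the algebra $\fg_S$ acts trivially on $H_1(F;\sigma)/H_1(F_S;\sigma)$. By Corollary \ref{dense} it is therefore an extension of $\bigoplus\fsl(H_1(F_S;\sigma))$, summed over the small representations of $F_S$, by an abelian ideal that is a sum of standard modules. This ideal equals its bracket with $\fg_S$. So it acts trivially on every irreducible representation, and lies in the kernel of every trace form.

The trace form of a representation of $\fsl_r$ is a nonnegative integer multiple of the standard one. Hence there is a direct sum $\tau_S$ of small representations of $F_S$, unique up to isomorphism, such that
\begin{equation}\label{killing}
\kappa(\rho(\alpha),\rho(\beta))=\tr\big(\alpha\beta\mid H_1(F_S;\tau_S)\big)\qquad(\alpha,\beta\in\fg_S).
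\end{equation}
By uniqueness, $\tau_{S'}$ restricts to $\tau_S$ when $S\subseteq S'$, and the class of $\tau_S$ is fixed by $\Lambda\cap\Aut(F_S)$. The distinct constituents of $\tau_S$ have total dimension at most $\dim\fs$. So its image has order at most $2^k$, by Lemma \ref{gap} when $|S|=m$ and by restriction otherwise.

\step{Step 4: Glue.} Among the sets of size $2k+1$, choose $T$ so that the image of $\tau_T$ is as large as possible. Let $S\supseteq T$. The image of $\tau_S$ is generated by at most $k$ letters, so by maximality it is the image of $F_T$. Realize $\tau_S$ on the space of $\tau_T$ as an extension of $\tau_T$. This realization is unique, since an operator commuting with the image of $F_T$ commutes with the whole image. The $\tau_S$ therefore fit together into a representation $\tau$ of $F$ with image of order at most $2^k$.

In $\eta_\tau$, the element $r_x(w)$ for $w\in F_B\cap\ker\tau$ acts by the identity plus a square-zero operator depending linearly on the class of $w$ in $H_1(F_B\cap\ker\tau)$. Together with Steps 1 and 2, this shows that $\eta_\tau\oplus\rho$ is controlled. This is the reason for taking $h=2k$.

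Put $\fs'=\Lie_{\eta_\tau}(\Gamma)$ and $\tilde\fg=\Lie_{\eta_\tau\oplus\rho}(\Gamma)\subseteq\fs'\oplus\fs$. The ideal $\tilde\fj^1$ of $\tilde\fg$ given by Proposition \ref{ideals} projects onto $\fj^1=\fs$. Any two of its defining brackets, together with $T$, involve at most $18k+9\le m$ letters. So by \eqref{killing}, the Killing form of $\fs$ and the trace form of $\eta_\tau$ agree on all of $\tilde\fj^1$.

Suppose $\tilde\fg$ contained $0\oplus\fs$. Then so would the ideal $\tilde\fj^1$, and $\kappa$ would vanish. Hence $\tilde\fg\cap(0\oplus\fs)=0$, and $\tilde\fg$ is the graph of a surjection $\fs'\to\fs$. By Corollary \ref{dense}, this is an isomorphism on one summand $\fsl(H_1(F;\sigma))$ and zero on the others. $\square$

\subsection{The superrigidity theorem}

\begin{theorem}\label{main}
Let $\rho\colon\Lambda\to GL(W)$ be an irreducible representation of a subgroup $\Lambda\subseteq\Gamma$ with $D=[\Gamma:\Lambda]\cdot\dim W\le2^{n^2/3000}$. Suppose that the Zariski closure of $\rho(\Lambda)$ has dimension at most $2^{n/100}$, and put $q=D^{5/n}$. Then there are a surjection $g\colon F\to G$ with $|G|\le q$ and an algebraic representation $\tilde\rho\colon\mathbf H_g\to GL(W)$ such that $\Gamma[q]\subseteq\Lambda\cap\Gamma_g^1$ and $\rho=\tilde\rho\circ\eta_g$ on $\Gamma[q]$.
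\end{theorem}

\pf If $D=1$, then $\rho$ is trivial or $\det$, and Lemma \ref{cong} applies. Assume $D\ge2$.

\step{Step 1: Identify the simple factors.} The Lie algebra $\fg=\Lie_\rho(\Gamma)$ is reductive because $W$ is irreducible. It is semisimple because, by Theorem \ref{T}, finite index subgroups of $\Gamma$ have finite abelianization. The stabilizer in $\Lambda$ of a simple factor $\fs$ has index at most $2^{n/100}D$ in $\Gamma$. So Proposition \ref{simple} applies to its adjoint action on $\fs$, and attaches a small representation $\sigma_\fs$ of $F$ to $\fs$.

\step{Step 2: Construct $\tilde\rho$.} The sum of the distinct $\sigma_\fs$ has dimension at most $\dim\fg$. By uniqueness its class is fixed by $\Lambda$. Let $g\colon F\to G$ be the surjection onto its image. Lemma \ref{gap} gives $|G|\le D^{1/(n-4k-1)}\le q$.

By Step 1 and Theorem \ref{GLthm}, $\Lie_{\eta_g\oplus\rho}(\Gamma)$ is the graph of a homomorphism $\Lie\mathbf H_g\to\fg$. Since $\mathbf H_g$ is simply connected, this integrates to $\tilde\rho\colon\mathbf H_g\to GL(W)$.

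\step{Step 3: Remove the finite part.} For $\gamma\in\Lambda_0=\Lambda\cap\Gamma_g^1$, put
$$f(\gamma)=\rho(\gamma)\,\tilde\rho(\eta_g(\gamma))^{-1}.$$
The group $\Lambda_0$ normalizes the graph, so $f(\gamma)$ centralizes $\tilde\rho(\mathbf H_g)$. Hence $f$ is a homomorphism. It has finite image, because the graph of $\tilde\rho$ is the identity component of the Zariski closure of $(\eta_g\oplus\rho)(\Lambda_0)$.

The representation $\Ind_{\Lambda_0}^\Gamma f$ is therefore unitary, and its dimension is at most
$$2|G|^{n+1}D\le2D^{2.1}\le2^L.$$
Since $(2D^{2.1})^{3/(2n)}\le q$, Theorem \ref{unitary} and Lemma \ref{cong} show that $\Gamma[q]$ acts trivially on it. This says that $\Gamma[q]\subseteq\Lambda_0$ and that $f$ is trivial on $\Gamma[q]$. $\square$

\section{Applications}\label{applications}

\subsection{Congruence subgroups and bounded depth}

Taking $W$ trivial in Theorem \ref{main} gives the congruence subgroup property in a range.

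\begin{corollary}
For large $n$, a subgroup of $\Aut(F_n)$ of index $D\le2^{n^2/3000}$ contains $\Gamma[D^{5/n}]$.
\end{corollary}

The next corollary is the analog for $\Aut(F_n)$ of Harman's principle that exponential growth forces bounded depth. No compatibility between different $n$ is assumed.

\begin{corollary}
Let $\Lambda_n\subseteq\Aut(F_n)$ have index at most $C^n$, and let $W_n$ be a representation of $\Lambda_n$ of dimension at most $2^{n/200}$. Put $q=(2C)^5$. For all large $n$ we have $\Gamma[q]\subseteq\Lambda_n$, and each composition factor of $W_n$ agrees on $\Gamma[q]$ with an algebraic representation of some $\mathbf H_g$ with $|G|\le q$. In particular, the kernel of the action of $\Gamma[q]$ on $H_1(N_q;\C)$ acts unipotently on $W_n$.
\end{corollary}

\pf Apply Theorem \ref{main} to each composition factor, with $D\le(2C)^n$. For the last statement, note that $H_1(\ker g;\C)$ is a quotient of $H_1(N_q;\C)$. $\square$

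\subsection{Harman's conjecture on representation growth}

The following was conjectured in \cite[Section 5.4]{Ha}.

\begin{corollary}
For every $C>0$ there is a number $b(C)$, independent of $n$ and $p$, that bounds the number of irreducible smooth representations of $SL_n(\Z_p)$ of dimension less than $C^n$.
\end{corollary}

\pf First let $n$ be large in terms of $C$. The group $\SAut(F_n)$ has dense image in $SL_n(\Z_p)$, so it is enough to count its irreducible unitary representations of dimension less than $C^n$. Induce these to $\Gamma$ and apply Theorem \ref{unitary}. Each occurs in some $M(G,\chi)$ with $|G|\le2C^{3/2}$, and there are boundedly many such pairs $(G,\chi)$.

The number of constituents of $M(G,\chi)$ is at most the dimension of its commutant. This is at most the number of $\SAut(F_n)$-orbits on $\Hom(F_n,G\times G)$. For large $n$, two such homomorphisms with the same image are Nielsen equivalent (see \cite[Section 2]{CDM}). So the number of orbits is at most twice the number of subgroups of $G\times G$.

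Finitely many $n\ge2$ remain. In a nontrivial smooth representation, an elementary matrix $E$ has order $p^j$ for some $j\ge1$. It is conjugate to $E^{u^2}$ for every unit $u$, so it has at least $p^j/8$ distinct eigenvalues. This leaves finitely many pairs $(p,j)$. For each of them the closed normal subgroup generated by $E^{p^j}$ is open, so only finitely many irreducible representations arise. $\square$

\section{Questions}\label{questions}

\subsubsection*{Large Zariski closures}

We have not been able to remove the bound on the Zariski closure from Theorem \ref{main}. Its essential use is in showing that the adjoint representation on a simple factor is controlled.

\begin{conjecture}
There is a constant $c>0$ such that, for large $n$, every irreducible representation of $\Aut(F_n)$ of dimension at most $2^{cn^2}$ agrees on a congruence subgroup with an algebraic representation of some $\mathbf H_g$.
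\end{conjecture}

\subsubsection*{Beyond a quadratic exponent}

The full congruence subgroup problem for $\Aut(F_n)$ remains open. Our constants are far from optimal, but a new phenomenon appears at index $2^{O(n^2)}$. For $G=\Z/3\Z$, the group $\Gamma_g^1$ maps onto a finite index subgroup of $SL_{n-1}(\Z[e^{2\pi i/3}])$, and this arithmetic group has non-congruence subgroups of index $2^{O(n^2)}$ \cite{BMS}. Are their preimages congruence subgroups of $\Aut(F_n)$?

\end{document}
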